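\documentclass[a4paper]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\norm}[1]{\lVert#1\rVert}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\fE}{\mathfrak{E}}
\newcommand{\eps}{\varepsilon}

\title[Transport noise regularizes the singular SQG equation]{On global well-posedness by transport noise for the supercritical singular surface quasi-geostrophic equation}
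\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
With space-time white noise and weak or no dissipation, the surface quasi-geostrophic equation is a supercritical singular SPDE, for which convex integration gives infinitely many solutions. We prove that an arbitrarily weak, sufficiently rough Kraichnan transport noise makes the equation globally well posed. Uniqueness holds in the same class in which it fails without transport noise, and the solution is the limit of the solutions with mollified forcing. The additive noise is generic: we only ask that its heat convolution has spatial regularity better than $-1/2$. For space-time white noise and its derivatives of order less than $1/2$, there is exactly one invariant measure.
\end{abstract}
\maketitle

\section{Introduction}

This paper asks whether noise can single out one solution of the surface quasi-geostrophic (SQG) equation when the forcing is too rough for the dissipation. On the torus $\T^2$ we consider
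\begin{equation}\label{sqg}
\begin{split}
\mathrm{d}\theta+u\cdot\nabla\theta\dd t+\sum_{k}\sigma_k\cdot\nabla\theta\circ\mathrm{d}\beta^k&=-\nu\Lambda^\gamma\theta\dd t+\mathrm{d}W,\\
u=\nabla^\perp\Lambda^{-1}\theta&=\cR^\perp\theta,
\end{split}
\end{equation}
with $\Lambda=(-\Delta)^{1/2}$, $\nu\ge0$ and $\gamma\in[0,3/2)$. The index $k$ runs over $\mathbb{Z}^2\setminus\{0\}$, and the $\beta^k$ are independent Brownian motions on a stochastic basis $(\Omega,\mathcal F,(\mathcal F_t),\Prob)$. The transport noise is the Kraichnan noise \cite{Kra68} of intensity $\eps$ and H\"older exponent $\alpha$,
\[
\sigma_k=\eps\,|k|^{-1-\alpha}\,\frac{k^\perp}{|k|}\,e_k ,
\]
where $e_k=\sqrt2\cos(k\cdot x)$ on one half of the lattice and $e_k=\sqrt2\sin(k\cdot x)$ on the opposite half. The additive noise $W$ is any continuous adapted distribution-valued process with $W_0=0$. It enters only through its heat convolution
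\[
z_t:=\int_0^te^{(t-r)\Delta}\dd W_r:=W_t+\int_0^t\Delta e^{(t-r)\Delta}W_r\dd r .
\]

As usual, \eqref{sqg} is read in It\^o form. We have $\sum_k\sigma_k\otimes\sigma_k=2\kappa\,\mathrm{Id}$ for a constant $\kappa$, and we set
\[
L:=\kappa\Delta-\nu\Lambda^\gamma,\qquad N(f,g):=\tfrac12\nabla\cdot(g\cR^\perp f+f\cR^\perp g),\qquad N(f):=N(f,f).
\]
By Lemma \ref{lem:bilinear}, $N$ is well defined on $H^{-1/2}$.

\begin{definition}\label{def:sol}
A weak solution to \eqref{sqg} is an adapted process $\theta$ with paths in $L^2_{\rm loc}([0,\infty);H^{-1/2})$ such that, for every trigonometric polynomial $\varphi$, almost surely for all $t$,
\[
\langle\theta_t-\theta_0-W_t,\varphi\rangle=\int_0^t\langle L\theta-N(\theta),\varphi\rangle\dd r+\sum_k\int_0^t\langle\theta,\sigma_k\cdot\nabla\varphi\rangle\dd\beta^k .
\]
\end{definition}

We can now state the main theorem. The Besov spaces $B^r_{p,q}$ and the H\"older spaces $\cC^r$ are defined in Section \ref{sec:notation}.

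\begin{theorem}\label{thm:main}
Let $0\le s_0<s<1/2$. There are $Q<\infty$ and $\alpha_0>0$, depending only on $s_0$ and $s$, such that the following holds with $X:=B^{-s}_{4,Q}$ for all $\alpha\in(0,\alpha_0]$, $\eps>0$, $\nu\ge0$ and $\gamma\in[0,3/2)$. Assume that
\begin{equation}\label{ass:z}
z\in C([0,\infty);\cC^{-s_0})\qquad\text{almost surely,}
\end{equation}
and let $\theta_0$ be an $\mathcal F_0$-measurable $X$-valued random variable.
\begin{enumerate}
\item There is a weak solution $\theta$ to \eqref{sqg} with paths in $C([0,\infty);X)$. If $\theta_0\in\cC^{-s_0}$, its paths lie in $C([0,\infty);\cC^{-s})$.
\item Every weak solution with the same data and with paths in
\[
\bigcap_{p<\infty}L^p_{\rm loc}([0,\infty);B^{-1/2}_{\infty,1})\qquad\text{or}\qquad\bigcap_{p<\infty}L^p_{\rm loc}([0,\infty);X)
\]
coincides with $\theta$.
\item Let $\nu_n\to\nu$, and let $\theta_0^n\to\theta_0$ in $X$ and $z^n\to z$ in $C([0,T];\cC^{-s_0})$, both in probability. Then the corresponding solutions converge to $\theta$ in $C([0,T];X)$ in probability.
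\end{enumerate}
\end{theorem}

Some comments on the scope of the theorem are in order.
\begin{itemize}
\item Let $\dot W=\Lambda^\delta\xi$, where $\xi$ is space-time white noise and $0\le\delta<1/4$, and let $\theta_0$ be smooth. For $\eps=0$, the first class in (2) contains infinitely many solutions, and there are infinitely many ergodic stationary solutions \cite{HLZZ23}. For every $\eps>0$ this class contains exactly one solution. Moreover, there is exactly one invariant measure on $X$ (Theorem \ref{thm:ergodic}). The inviscid case $\nu=0$ is included.
\item Condition \eqref{ass:z} is pathwise. It requires no moments and no independence from the $\beta^k$. It covers $\Lambda^\delta\xi$ for all $\delta<1/2$, fractional and non-Gaussian noises, and static forces of regularity better than $-5/2$. At $s=1/2$ one reaches the limit of the regularity for which the non-linearity is classically defined.
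\item Existence is as much an issue as uniqueness. White noise injects both quadratic invariants of SQG at an infinite rate, so neither of them gives an a priori bound on $\theta$.
\item The main tool is a maximal $L^q_tL^p_x$ regularity estimate for the linear Kraichnan equation, with a gain of $2-2\alpha$ derivatives (Proposition \ref{prop:linear}). It cannot be read off from the term $\kappa\Delta$, whose contribution to the formal balance of every $L^p$ norm is cancelled by the It\^o correction.
\item The threshold $\alpha_0$ is not optimized. For space-time white noise, scaling suggests the range $\alpha<1/3$, which we do not reach. We make no claim about the limit $\eps\to0$.
\end{itemize}

\subsection{Literature on SQG with additive noise}
Global weak solutions to the deterministic equation go back to Resnick \cite{Res95} and Marchand \cite{Mar08}. Non-uniqueness in spaces of negative regularity was proved by Buckmaster, Shkoller and Vicol \cite{BSV19}, and for steady states by Cheng, Kwon and Li \cite{CKL21}.

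With space-time white noise and $\eps=0$, the equation is subcritical only if $\nu>0$ and $\gamma>4/3$. Forstner and Saal \cite{FS21} solved it locally in this range; for the full Laplacian see also \cite[Remark 2.1]{Yam26}. Beyond the subcritical range, the initial value problem has been approached by convex integration. Hofmanov\'a, Zhu and Zhu \cite{HZZ23} treated spatial white noise, and Hofmanov\'a, Luo, Zhu and Zhu \cite{HLZZ23} treated $\Lambda^\delta\xi$ with $\delta<1/4$. Bechtold, Lange and Wichmann \cite{BLW23} showed that the method needs only regularity of a stochastic convolution. Their paper is our starting point, and the notion of generic additive noise is taken from it. None of these constructions shows that its solutions are limits of the equation with mollified noise.

\subsection{Regularization by transport noise}
Spatially smooth transport noise need not prevent convex integration \cite{HLP24}. Coghi and Maurelli \cite{CM23} discovered that rough Kraichnan noise produces a coercive term in negative Sobolev norms, and deduced uniqueness for the 2D Euler equations with $L^p$ vorticity. The linear effect is studied in \cite{GGM24,DGP25,Row25}. It has been applied to generalized SQG equations in \cite{BGM24,JL24,BG26,LT26}, and to zeroth order velocity laws, such as that of SQG, by Galeati, Luongo and Pappalettera \cite{GLP26}. These are the closest earlier results. Their uniqueness theorems concern function-valued solutions, for which the transport structure provides a priori $L^p$ bounds. To our knowledge, transport noise has not previously been shown to make a supercritical singular SPDE well posed.

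Our proof uses several known ideas. High modes of a transport noise act as a diffusion \cite{Gal20,FL21}, and Agresti \cite{Agr24} combined this effect with $L^p$ methods. The H\"older exponent of the noise serves as a small parameter in \cite{GK95}. Subtracting a convolution with a semigroup that does not belong to the equation is the modified Da Prato--Debussche trick of \cite{HLZZ23}. Frequency cut-offs adapted to the size of the solution were used by Hairer and Rosati \cite{HR24}.

\subsection{Structure of the paper}
Section \ref{sec:notation} fixes notation and parameters. Theorem \ref{thm:main} is proved in Section \ref{sec:main}. In Section \ref{sec:examples} we check \eqref{ass:z} for concrete noises. Section \ref{sec:consequences} treats mollified noise and unique ergodicity. Two deterministic lemmas are proved in the appendix.

\section{Notation and preliminaries}\label{sec:notation}

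All data and solutions are real and have zero mean on $\T^2=(\R/2\pi\mathbb Z)^2$, and $\norm{\cdot}_p$ is the $L^p$ norm. Fix a smooth radial $\chi:\R^2\to[0,1]$ with $\chi(\xi)=1$ for $|\xi|\le1$ and $\chi(\xi)=0$ for $|\xi|\ge2$. Let $S_j$ be the Fourier multiplier with symbol $\chi(2^{-j}\cdot)$, and let $\Delta_j=S_j-S_{j-1}$ for $j\ge0$. Note that $S_{-1}$ vanishes on mean-free distributions. We set
\[
\norm{f}_{B^r_{p,q}}:=\bigl\lVert(2^{jr}\norm{\Delta_jf}_p)_{j\ge0}\bigr\rVert_{\ell^q},\qquad\norm{f}_{H^r}:=\norm{\Lambda^rf}_2\eqsim\norm{f}_{B^r_{2,2}},
\]
and write $\cC^r$ for the closure of the smooth functions in $B^r_{\infty,\infty}$. The radial retraction of a normed space $E$ onto its ball of radius $R$ is denoted by $\Pi^E_R$. It is $2$-Lipschitz.

By the symmetries of the lattice, $\sum_{|k|>\lambda}\sigma_k\otimes\sigma_k=2\kappa(\lambda)\,\mathrm{Id}$, where
\begin{equation}\label{eq:kappa}
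\kappa(\lambda):=\frac{\eps^2}4\sum_{|k|>\lambda}|k|^{-2-2\alpha},\qquad\kappa(\lambda)\ge c_0\,\eps^2\alpha^{-1}\lambda^{-2\alpha}\quad\text{for }\lambda\ge1 .
\end{equation}
Here $\alpha\le1/10$, the constant $c_0>0$ is absolute, and $\kappa=\kappa(0)$.

Given $s_0$ and $s$, we fix
\[
h:=\tfrac1{10}\min\{s-s_0,\tfrac12-s\}\le\tfrac1{40},\qquad Q\in4\mathbb N\ \text{ with }\ 2/Q\le h .
\]
We always assume $\alpha\le h/10$ and write $\mu:=2-2\alpha$. Finitely many further smallness conditions will determine $\alpha_0$. Besides $X=B^{-s}_{4,Q}$ we use $Y:=B^{-s+h}_{Q,Q}$. Then
\[
\cC^{-s_0}\hookrightarrow Y\hookrightarrow\cC^{-s},\qquad X\hookrightarrow B^{-1/2}_{4,4}\cap H^{-1/2},
\]
and both $Y$ and $H^{1/2-\alpha}$ embed compactly into $X$. For $E=B^\sigma_{p,Q}\in\{X,Y\}$ we put $E^-:=B^{\sigma-2+3h}_{p,\infty}$.

The constants $c,C$ and those implicit in $\lesssim$ may depend on the fixed parameters, unless we say otherwise. Constants called $c_1,C_1$ are independent of $\alpha$ and $\eps$.

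For a continuous adapted process $U\ge0$, we write $\mathrm{d}U\preceq A\dd t$ if $U-U_0-\int_0^\cdot A\dd t$ is a local supermartingale. Suppose that $\mathrm{d}U\preceq(A-A')\dd t$ with $A,A'\ge0$. Optional stopping and Fatou's lemma give, for bounded stopping times $\tau$ and $R>0$,
\begin{equation}\label{eq:super}
\max\Bigl\{\E\Bigl[U_\tau+\int_0^\tau A'\dd t\Bigr],\ R\,\Prob\Bigl(\sup_{t\le\tau}U_t\ge R\Bigr)\Bigr\}\le\E\Bigl[U_0+\int_0^\tau A\dd t\Bigr].
\end{equation}
Inequalities $\mathrm{d}U_j\preceq A_j\dd t$ can be summed whenever $\sum_j(U_j(0)+\int_0^T|A_j|\dd t)$ is almost surely finite for all $T$. Indeed, after localization, \eqref{eq:super} applied to the tails shows that $\sum_jU_j$ converges locally uniformly in time, and Fubini's theorem gives $\mathrm{d}\sum_jU_j\preceq\sum_jA_j\dd t$. By It\^o's formula we may also use integrating factors, and $\mathrm{d}U\preceq A\dd t$ implies $\mathrm{d}\Phi(U)\preceq\Phi'(U)A\dd t$ for smooth, increasing and concave $\Phi$.

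\section{Regularization by transport noise}\label{sec:main}

The proof of Theorem \ref{thm:main} has three steps:
\begin{enumerate}
\item maximal regularity for the linear equation,
\item a decomposition $\theta=Z+v$ which yields a local solution,
\item a priori bounds on $v$ which exclude blow-up.
\end{enumerate}

\subsection{The linear equation}
We study
\begin{equation}\label{eq:linear}
\mathrm{d}w+\sum_k\sigma_k\cdot\nabla(w+g)\dd\beta^k=(Lw+F)\dd t
\end{equation}
with progressively measurable $F$ and $g$. Solutions are understood as in Definition \ref{def:sol}, but with paths in $L^2_{\rm loc}H^{-3/4}$. This makes sense because $\sum_k|\langle w,\sigma_k\cdot\nabla\varphi\rangle|^2\lesssim_\varphi\norm{w}_{H^{-1}}^2$. All statements in this subsection also hold up to a stopping time, with the same proofs.

\subsubsection{The It\^o correction}
At frequency $\lambda$, the lower modes of the noise merely transport, and the higher modes diffuse. The next lemma shows that the error in this picture has the strength of a single dyadic shell of the noise. By \eqref{eq:kappa}, the diffusion is stronger by a factor $1/\alpha$.

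Let $\psi\in C_c^\infty(\R^2)$ be real, even and supported in $\{|\xi|\le2\}$. Let $\lambda=2^j$, and let $P$ be the multiplier with symbol $\psi(\cdot/\lambda)$. For $v\in H^{-3/4}$ define
\begin{align*}
\Gamma(v)&:=\frac12\sum_k|P(\sigma_k\cdot\nabla v)|^2,\\
\Gamma'(v)&:=\sum_k\bigl|P(\sigma_k\cdot\nabla v)-\mathbf 1_{|k|\le4\lambda}\,\sigma_k\cdot\nabla Pv\bigr|^2,\\
\fE_j(v)&:=\omega_j*\Bigl(|\nabla S_{j+3}v|^2+\lambda^2\sum_{l>j}4^{j-l}|\Delta_lv|^2\Bigr),
\end{align*}
where $\omega_j(y)=\lambda^2(1+\lambda|y|)^{-10}$ and the convolution is over $\R^2$. By Bernstein's inequality, for $p\ge2$,
\begin{equation}\label{eq:Enorm}
\norm{\fE_j(v)}_{p/2}\le C_1\lambda^2\Bigl(\sum_l2^{-|l-j|}\norm{\Delta_lv}_p\Bigr)^2 .
\end{equation}

\begin{lemma}\label{lem:ito}
Pointwise on $\T^2$, with $C_1$ depending only on $\psi$,
\[
\Gamma(v)\le(\kappa-\kappa(4\lambda))|\nabla Pv|^2+C_1\eps^2\lambda^{-2\alpha}\fE_j(v),\qquad\Gamma'(v)\le C_1\eps^2\lambda^{-2\alpha}\fE_j(v).
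\]
\end{lemma}

\begin{proof}
Implicit constants in this proof depend only on $\psi$. Let $\phi$ be the kernel of $P$ on $\R^2$, let $n_k=k^\perp/|k|$, and put
\[
V_k(x):=\int_{\R^2}\phi(y)e^{-ik\cdot y}\nabla v(x-y)\dd y .
\]
Then $V_0=\nabla Pv$ and $P(e^{ik\cdot x}\nabla v)=e^{ik\cdot x}V_k$. Pairing $k$ with $-k$, we obtain
\begin{align*}
\Gamma(v)&=\frac{\eps^2}2\sum_k|k|^{-2-2\alpha}|n_k\cdot V_k|^2,\\
\Gamma'(v)&=\eps^2\sum_k|k|^{-2-2\alpha}\bigl|n_k\cdot(V_k-\mathbf 1_{|k|\le4\lambda}V_0)\bigr|^2 .
\end{align*}
Only the frequencies $\xi$ of $v$ with $|\xi+k|\le2\lambda$ contribute to $V_k$.

For $|k|\le4\lambda$ we may therefore replace $v$ by $S_{j+3}v$. The Cauchy--Schwarz inequality gives
\[
|V_k|+|V_0|\lesssim\fE_j(v)^{1/2},\qquad|V_k-V_0|\lesssim\lambda^{-1}|k|\,\fE_j(v)^{1/2}.
\]
Replacing $V_k$ by $V_0$ in this part of $\Gamma(v)$ yields exactly $(\kappa-\kappa(4\lambda))|\nabla Pv|^2$. The error of this replacement, and the corresponding part of $\Gamma'(v)$, are bounded by a constant times
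\[
\eps^2\lambda^{-1}\sum_{|k|\le4\lambda}|k|^{-1-2\alpha}\,\fE_j(v)\lesssim\eps^2\lambda^{-2\alpha}\fE_j(v).
\]

For $2^l<|k|\le2^{l+1}$ with $l\ge j+2$, we may replace $v$ by $\tilde v_l=\sum_{i=l-1}^{l+2}\Delta_iv$. Since $n_k\cdot k=0$, integration by parts gives
\[
n_k\cdot V_k(x)=n_k\cdot\int_{\R^2}\nabla\phi(y)e^{-ik\cdot y}\tilde v_l(x-y)\dd y .
\]
We have $|\nabla\phi|\lesssim\lambda\omega_j$, and the periodization of $\nabla\phi$ is $O(\lambda^3)$. Bessel's inequality on $\T^2$ thus yields
\[
\sum_{2^l<|k|\le2^{l+1}}|n_k\cdot V_k|^2\lesssim\lambda^4\,\omega_j*|\tilde v_l|^2 .
\]
It remains to use $|k|^{-2-2\alpha}\le\lambda^{-2\alpha}4^{-l}$ and to sum over $l$.
\end{proof}

\subsubsection{Maximal regularity}

\begin{proposition}\label{prop:linear}
Let $p$ be an even integer, let $q$ be a multiple of $p$, and write $B^r=B^r_{p,q}$. There is $\alpha_1(p,q)>0$ such that the following holds for $\alpha\le\alpha_1$ and $|r|\le1/2$. If almost surely
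\[
w_0\in B^{r-\mu/q},\qquad F\in L^q_{\rm loc}B^{r-\mu},\qquad g\in L^q_{\rm loc}B^{r+2\alpha},
\]
then \eqref{eq:linear} has a unique solution. Its paths lie in $C([0,\infty);B^{r-\mu/q})\cap L^q_{\rm loc}B^r$, and
\begin{equation}\label{eq:maxreg}
\mathrm{d}\norm{w}_{B^{r-\mu/q}}^q\preceq\bigl(-c\norm{w}_{B^r}^q+C\norm{F}_{B^{r-\mu}}^q+C\norm{g}_{B^{r+2\alpha}}^q\bigr)\dd t ,
\end{equation}
with $c,C>0$ independent of $\nu$.
\end{proposition}

\begin{proof}
\emph{The estimate.} We first prove \eqref{eq:maxreg} and continuity in time for a solution with paths in $L^q_{\rm loc}B^r$. Here we allow $|r|\le3/4$. Take $P=\Delta_j$ and $f=\Delta_jw$, and set
\[
a_j=\norm{f}_p,\qquad\bar a_j=\sum_l2^{-|l-j|}a_l,\qquad\bar b_j=\sum_l2^{-|l-j|}\norm{\Delta_lg}_p .
\]
The process $f$ is a finite-dimensional semimartingale. By It\^o's formula, the drift of $a_j^q$ equals
\begin{align*}
&qa_j^{q-p}\int\Bigl((p-1)f^{p-2}\bigl(\Gamma(w+g)-\kappa|\nabla f|^2\bigr)-\nu f^{p-1}\Lambda^\gamma f+f^{p-1}\Delta_jF\Bigr)\dd x\\
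&\qquad+\frac{q(q-p)}2\,a_j^{q-2p}\sum_k\Bigl(\int f^{p-1}\Delta_j\bigl(\sigma_k\cdot\nabla(w+g)\bigr)\dd x\Bigr)^2 .
\end{align*}
The term with $\nu$ is non-positive, because $e^{-t\Lambda^\gamma}$ is a contraction on $L^p$. Since $\int f^{p-1}\sigma_k\cdot\nabla f\dd x=0$, the sum in the second line is at most
\[
2a_j^p\int f^{p-2}\bigl(\Gamma'(w)+2\Gamma(g)\bigr)\dd x .
\]
In the first line we use $\Gamma(w+g)\le(1+\eta)\Gamma(w)+(1+\eta^{-1})\Gamma(g)$ with $\eta=\kappa(4\lambda)/(2\kappa)$. Lemma \ref{lem:ito} gives
\[
\Gamma(w+g)-\kappa|\nabla f|^2\le-\tfrac12\kappa(4\lambda)|\nabla f|^2+C_1\eps^2\lambda^{-2\alpha}\fE_j(w)+C\lambda^{2\alpha}\Gamma(g),
\]
and also $\norm{\Gamma(g)}_{p/2}\le C\lambda^2\bar b_j^2$. Next,
\[
a_j^p=-(p-1)\int f^{p-2}\nabla f\cdot\nabla\Delta^{-1}f\dd x\le C_1\lambda^{-1}a_j^{p/2}\Bigl(\int f^{p-2}|\nabla f|^2\dd x\Bigr)^{1/2},
\]
so that $\int f^{p-2}|\nabla f|^2\dd x\ge c_1\lambda^2a_j^p$. Combining these bounds with \eqref{eq:kappa}, \eqref{eq:Enorm} and the inequalities of H\"older and Young, we find
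\begin{multline*}
\mathrm{d}a_j^q\preceq\lambda^\mu\Bigl(-c_1\eps^2\alpha^{-1}a_j^q+C_1\eps^2\bar a_j^q\\
+C(\lambda^{2\alpha}\bar b_j)^q+C(\lambda^{-\mu}\norm{\Delta_jF}_p)^q\Bigr)\dd t ,
\end{multline*}
where $c_1,C_1$ depend only on $p$ and $q$. We multiply by $\lambda^{rq-\mu}$ and sum over $j$. As $|r|\le3/4$, we have $\sum_j2^{jrq}\bar a_j^q\le C_1\norm{w}_{B^r}^q$. As $|r+2\alpha|<1$, the terms $\bar b_j$ are controlled by $\norm{g}_{B^{r+2\alpha}}$ in the same way. For small $\alpha$ the first term absorbs the second. The summation rule of Section \ref{sec:notation} now gives \eqref{eq:maxreg}, together with locally uniform convergence of $S_nw$ in $B^{r-\mu/q}$.

\emph{Uniqueness} follows from the case $p=q=2$, $r=-3/4$.

\emph{Existence.} By localization and uniqueness, we may work on $[0,T]$ and assume that the norms of the data have finite $q$-th moments. Replace the data by $S_nw_0$, $S_nF$, $S_ng$. Keep only the stochastic integrals with $|k|\le n$, and leave $L$ unchanged. Since $\kappa(n)>0$, this is a uniformly parabolic linear SPDE with smooth coefficients and data. It has a spatially smooth solution $w^n$ \cite[Chapter 4]{Roz90}.

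Omitting stochastic integrals only decreases the drift computed above. Hence $w^n$ obeys \eqref{eq:maxreg} and is bounded in the reflexive space $L^q(\Omega\times(0,T);B^r)$. The weak formulation is linear and continuous in $w$, and
\[
\sum_{|k|>n}|\langle w,\sigma_k\cdot\nabla\varphi\rangle|^2\lesssim_\varphi n^{-1/2}\norm{w}_{H^{-3/4}}^2 .
\]
Thus any weak limit, with continuous versions of its Fourier coefficients, solves \eqref{eq:linear}.
\end{proof}

From now on $\alpha$ is so small that Proposition \ref{prop:linear} applies to the pairs $(p,q)=(2,2)$, $(4,4)$, $(4,Q)$ and $(Q,Q)$.

\subsubsection{Lower order perturbations}

\begin{corollary}\label{cor:lip}
Let $E\in\{X,Y\}$. Let $F=F(t,\omega,\cdot):E\to E^-$ be progressively measurable and Lipschitz, uniformly in $(t,\omega)$. Assume that almost surely $F(0)\in L^Q_{\rm loc}E^-$, $g\in L^Q_{\rm loc}\cC^{-s_0}$ and $w_0\in E$. Then \eqref{eq:linear} with source $F(w)$ has a unique solution with paths in $C([0,\infty);E)$. If $\tilde w$ solves a second problem of this type, then
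\begin{equation}\label{eq:stab}
\mathrm{d}\norm{w-\tilde w}_E^Q\preceq C\bigl(\norm{w-\tilde w}_E^Q+\norm{F(w)-\tilde F(w)}_{E^-}^Q+\norm{g-\tilde g}_{\cC^{-s_0}}^Q\bigr)\dd t .
\end{equation}
\end{corollary}

\begin{proof}
Write $E=B^\sigma_{p,Q}$ and $r=\sigma+\mu/Q$. Since $2\alpha+\mu/Q<2h$, we have $E^-\hookrightarrow B^{r-\mu}_{p,Q}$ and $\cC^{-s_0}\hookrightarrow B^{r+2\alpha}_{p,Q}$. So \eqref{eq:stab}, and with it uniqueness, follows from \eqref{eq:maxreg}.

For existence, localize as before and map $v$ to the solution with source $F(v)$. By \eqref{eq:maxreg} with the integrating factor $e^{-Mt}$, this map is a contraction for the norm $(\E\int_0^Te^{-Mt}\norm{v}_E^Q\dd t)^{1/Q}$ once $M$ is large.
\end{proof}

\begin{corollary}\label{cor:smooth}
Let $w$ have continuous paths in $X$ and solve \eqref{eq:linear} with $g=0$ and $F=G-N(A,w)$, where $\norm{A_t}_X\le R$ and $G$ is locally bounded in $X$. Then almost surely
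\[
w\in L^2_{\rm loc}H^{1/2-\alpha}\cap L^4_{\rm loc}B^{9h}_{4,4}.
\]
If $G=0$, then $\E\int_0^T\norm{w}_{H^{1/2-\alpha}}^2\dd t\lesssim_R\E[\norm{w_0}_X^2+\int_0^T\norm{w}_X^2\dd t]$.
\end{corollary}

\begin{proof}
Let $(p,r_*)=(2,1/2-\alpha)$ or $(4,9h)$. In both cases $r_*-\mu/p<-s$, so $w_0\in B^{r_*-\mu/p}_{p,p}$. Suppose that $w\in L^p_{\rm loc}B^r_{p,p}$ for some $r\in[-1/2,r_*)$. This holds for $r=-1/2$. By \eqref{eq:bil} with $p_1=4$,
\begin{equation}\label{eq:NAw}
\norm{N(A,w)}_{B^{r-3/2-s}_{p,p}}\lesssim\norm{A}_X\norm{w}_{B^r_{p,p}},\qquad-\tfrac12\le r<\tfrac12 .
\end{equation}
Since $h-\mu\le-3/2-s$, Proposition \ref{prop:linear} with $q=p$ improves $r$ to $\min\{r+h,r_*\}$. Finitely many steps give both claims.
\end{proof}

\subsection{Ansatz}
We build a global reference process $Z$. It carries the additive noise and all of its self-interaction, except for a smooth part. For $f\in Y$ and a small $\vartheta\in(0,1]$, define
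\[
N_\sharp(f):=\sum_j\Delta_jN\bigl(\Pi^Y_{\vartheta2^{j/4}}f\bigr),\qquad N_\flat(f):=N(f)-N_\sharp(f).
\]
By \eqref{eq:bil} with $p_1=\infty$ we have $\norm{\Delta_jN(f,g)}_Q\lesssim2^{j(1+2s-h)}\norm{f}_Y\norm{g}_Y$. Hence $N_\sharp:Y\to Y^-$ is Lipschitz with constant $C\vartheta$. Only indices with $2^j<(\norm{f}_Y/\vartheta)^4$ contribute to $N_\flat(f)$, so
\begin{equation}\label{eq:flat}
\norm{N_\flat(f)}_{H^{\alpha-3/2}}\lesssim_\vartheta\norm{f}_Y^4,\qquad\norm{N_\flat(f)}_4\lesssim_\vartheta\norm{f}_Y^{10}.
\end{equation}

For $m\ge0$ let $z^{(m)}$ solve $\mathrm{d}z^{(m)}=(\Delta-m)z^{(m)}\dd t+\mathrm{d}W$ with $z^{(m)}_0=0$. Then $z^{(m)}_t=z_t-m\int_0^te^{(t-r)(\Delta-m)}z_r\dd r$, so $z^{(m)}$ satisfies \eqref{ass:z}. A positive mass $m$ will be needed only in Section \ref{sec:consequences}.

Let $w$ be the $Y$-valued solution from Corollary \ref{cor:lip} for
\[
w_0=0,\qquad g=z^{(m)},\qquad F(w)=(L-\Delta)z^{(m)}-N_\sharp(z^{(m)}+w).
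\]
Then $Z:=z^{(m)}+w$ has paths in $C([0,\infty);Y)$, starts from zero, and satisfies
\[
\mathrm{d}Z+\sum_k\sigma_k\cdot\nabla Z\dd\beta^k=\bigl(LZ-N_\sharp(Z)-mz^{(m)}\bigr)\dd t+\mathrm{d}W .
\]
We fix $\vartheta$ so small that, in \eqref{eq:maxreg}, the negative term absorbs the contribution $C\vartheta^Q\norm{w}_Y^Q$ of $N_\sharp$. This gives, uniformly in $T$ and $m$,
\begin{equation}\label{eq:Z}
\E\int_0^T\norm{Z}_Y^Q\dd t\lesssim\E\int_0^T\norm{z^{(m)}}_{\cC^{-s_0}}^Q\dd t .
\end{equation}

Now $\theta=Z+v$ solves \eqref{sqg} if and only if $v_0=\theta_0$ and
\begin{equation}\label{eq:v}
\mathrm{d}v+\sum_k\sigma_k\cdot\nabla v\dd\beta^k=\bigl(Lv-N(v)-2N(Z,v)+G\bigr)\dd t,
\end{equation}
where $G:=mz^{(m)}-N_\flat(Z)$. By \eqref{eq:bil}, $N$ is bounded from $X\times X$ to $X^-$. Corollary \ref{cor:lip} therefore gives a global $X$-valued solution $v^R$ for the truncated source
\begin{equation}\label{eq:trunc}
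F(v)=-N\bigl(\Pi^X_R(Z+v)\bigr)+N_\sharp(Z)+mz^{(m)} .
\end{equation}
It solves \eqref{eq:v} up to $\tau_R:=\inf\{t:\norm{Z_t+v^R_t}_X\ge R\}$. These solutions are consistent. They define $v$ and $\theta=Z+v$ on $[0,\tau_*)$, where $\tau_*=\sup_R\tau_R$. If $\tau_*<\infty$, then $\theta$ is unbounded in $X$ on $[0,\tau_*)$.

\subsection{A priori bounds}
The first bound concerns the Hamiltonian of $v$. Put
\[
\cH:=\norm{v}_{H^{-1/2}}^2,\qquad\cD:=\norm{v}_{H^{1/2-\alpha}}^2 .
\]

\begin{lemma}\label{lem:ham}
If $\alpha$ is below an absolute constant, then, up to each $\tau_R$,
\[
\mathrm{d}\cH\preceq\bigl(-c\,\cD+C\norm{Z}_Y^4\,\cH+C\norm{Z}_Y^8+Cm^2\norm{z^{(m)}}_{\cC^{-s_0}}^2\bigr)\dd t ,
\]
with $c,C$ independent of $R$ and $m$.
\end{lemma}

\begin{proof}
After localization, Corollary \ref{cor:smooth} applies with $A=v+2Z$. So $\cD$ is locally integrable. By \eqref{eq:NAw}, $F=G-N(v+2Z,v)$ lies in $L^2_{\rm loc}H^{\alpha-3/2}$.

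Let $\chi_0=\chi-\chi(2\,\cdot)$ and
\[
\psi(\xi)=|\xi|^{-1/2}\chi_0(\xi)\Bigl(\sum_{i\in\mathbb Z}\chi_0(2^{-i}\xi)^2\Bigr)^{-1/2}.
\]
If $P_j$ has symbol $\psi(2^{-j}\cdot)$, then $\cH=\sum_{j\ge0}2^{-j}\norm{P_jv}_2^2$ exactly. We apply It\^o's formula and Lemma \ref{lem:ito} to each term and sum. Using \eqref{eq:kappa} and \eqref{eq:Enorm}, we get
\[
\mathrm{d}\cH\preceq\bigl(-\eps^2(c_1\alpha^{-1}-C_1)\cD+2\langle F,\Lambda^{-1}v\rangle\bigr)\dd t
\]
with absolute $c_1,C_1$.

We have $\langle N(v),\Lambda^{-1}v\rangle=0$ for smooth $v$, since $\cR^\perp v\cdot\nabla\Lambda^{-1}v=0$. By \eqref{eq:NAw} and density, this extends to $v\in H^{1/2-\alpha}$. By \eqref{eq:bil} with $p_1=\infty$ and interpolation,
\[
\norm{N(Z,v)}_{H^{\alpha-3/2}}\lesssim\norm{Z}_{\cC^{-s}}\norm{v}_{H^{s+\alpha-1/2}}\lesssim\norm{Z}_Y\,\cH^{1/4}\cD^{1/4}.
\]
Since $\norm{\Lambda^{-1}v}_{H^{3/2-\alpha}}=\cD^{1/2}$, Young's inequality and \eqref{eq:flat} finish the proof.
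\end{proof}

The space $H^{-1/2}$ is supercritical even for the full Laplacian, so this bound does not exclude blow-up. We upgrade it to a bound in the subcritical space
\[
X_*:=B^{-1/2+4h}_{4,\infty}.
\]

\begin{proposition}\label{prop:L4}
Let $m=0$ and let $\alpha$ be below an absolute constant. Almost surely, for every $T<\infty$, $v$ is bounded in $X_*$ on $[0,T\wedge\tau_*)$.
\end{proposition}

The idea is to estimate the $L^4$ energy below a large frequency $K$. Up to small powers of $K$, the estimate closes as long as this energy stays below $K^2$, and the roughness of $Z$ makes it grow at the large rate $K^{2s}$. However, when the energy is near $K^2$ we have $\cD\gtrsim K$. By Lemma \ref{lem:ham} this can last only for a time of order $1/K$. Since $s<1/2$, the total growth is small.

\subsection{Proof of Proposition \ref{prop:L4}}
Fix $T$ and $n$. By localization we may assume $\norm{\theta_0}_X\le n$, and we work up to
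\[
\varsigma:=T\wedge\tau_R\wedge\inf\{t:\norm{Z_t}_Y\ge n\}.
\]
Constants may depend on $T$ and $n$, but not on $R$ or on the integer $J$ below. Lemma \ref{lem:ham} and \eqref{eq:flat} give
\begin{equation}\label{eq:Dint}
\E\int_0^\varsigma\cD\dd t\lesssim1,\qquad\sup_{t\le\varsigma}\norm{G_t}_4\lesssim1 .
\end{equation}

\subsubsection{The functional}
Let $K=2^J$. For $j\ge J$ put $\lambda=2^j$, $f_j=S_jv$, $I_j=\int f_j^2|\nabla f_j|^2\dd x$ and $\rho_j=2^{-(2-16h)(j-J)}$. Define
\[
\cE:=\sum_{j\ge J}\rho_j\norm{f_j}_4^4,\qquad\cI:=\sum_{j\ge J}\rho_j\lambda^{-2\alpha}I_j .
\]
From $\norm{f_j}_4\lesssim\lambda^s\norm{v}_X$ and $\norm{f_j}_4\lesssim\norm{f_j}_{H^{1/2}}\lesssim\lambda^\alpha\cD^{1/2}$ we get
\begin{equation}\label{eq:Ebounds}
\cE\lesssim K^{4s}\norm{v}_X^4,\qquad\cE^{1/2}\lesssim K^{2\alpha}\cD .
\end{equation}
Moreover, $I_j\lesssim\lambda^{2-18h}\norm{v}_{B^{9h}_{4,4}}^4$. So Corollary \ref{cor:smooth} shows that $\int_0^\varsigma\cI\dd t<\infty$ almost surely. This justifies the summations and absorptions below.

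It\^o's formula and Lemma \ref{lem:ito} with $P=S_j$ give
\begin{multline}\label{eq:itoL4}
\mathrm{d}\norm{f_j}_4^4\preceq\Bigl(-12\kappa(4\lambda)I_j+C_1\eps^2\lambda^{-2\alpha}\int f_j^2\,\fE_j(v)\dd x\\
+4\bigl\langle f_j^3,S_j\bigl(G-N(v)-2N(Z,v)\bigr)\bigr\rangle\Bigr)\dd t .
\end{multline}
We sum with the weights $\rho_j$. By \eqref{eq:kappa}, the first term contributes at most $-c_1\eps^2\alpha^{-1}\cI$. For the other terms, note that
\begin{equation}\label{eq:weights}
\rho_j\lambda^\mu=K^\mu\,2^{(16h-2\alpha)(j-J)},\qquad15h\le16h-2\alpha\le\tfrac25 .
\end{equation}

\subsubsection{Stochastic error}
All implicit constants in this step are absolute. Set
\[
\Theta_j:=\sup_{l\ge J}2^{-|l-j|/4}\,2^{-l}I_l^{1/2}.
\]
By \eqref{eq:weights}, $\sum_{j\ge J}\rho_j\lambda^\mu\Theta_j^2\lesssim\cI$. We have $\Delta_lv=\Delta_lf_i$ whenever $i>l$. Lemma \ref{lem:incr} therefore gives
\begin{align*}
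\norm{\Delta_lv}_4^2&\lesssim2^{j-l}\Theta_j&&\text{for }l<j,\\
\norm{\Delta_lv}_4^2+\norm{f_{l+1}\Delta_lv}_2&\lesssim2^{(l-j)/4}\Theta_j&&\text{for }l\ge j .
\end{align*}
In particular $\norm{\nabla f_{j+3}}_4\lesssim\lambda\Theta_j^{1/2}$. Using Lemma \ref{lem:incr} once more, we get for $i\ge j$
\[
\norm{f_j(\cdot+y)-f_i}_4\lesssim(1+\lambda|y|)^{1/2}\,2^{(i-j)/8}\,\Theta_j^{1/2}.
\]
We write $f_j(\cdot+y)=f_i+(f_j(\cdot+y)-f_i)$, first with $i=j+3$ and then with $i=l+1$. This yields
\begin{align*}
\norm{f_j(\cdot+y)\nabla f_{j+3}}_2&\lesssim(1+\lambda|y|)^{1/2}\lambda\,\Theta_j,\\
\norm{f_j(\cdot+y)\Delta_lv}_2&\lesssim(1+\lambda|y|)^{1/2}\,2^{(l-j)/4}\,\Theta_j\qquad(l>j).
\end{align*}
Squaring and integrating against $\omega_j(y)$, we obtain $\int f_j^2\fE_j(v)\dd x\lesssim\lambda^2\Theta_j^2$. Hence the second term in \eqref{eq:itoL4} contributes at most $C_1\eps^2\cI$, with absolute $C_1$. For small $\alpha$, the first two terms together contribute at most $-c\,\cI$.

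\subsubsection{Commutator error}
Put $\bar\Theta_j:=(\cI/(\rho_j\lambda^\mu))^{1/2}$. Then $I_j^{1/2}\le\lambda\bar\Theta_j$, and $\bar\Theta_j$ decreases geometrically by \eqref{eq:weights}. With $\delta_yv=v(\cdot-y)-v$, Lemma \ref{lem:incr} gives
\begin{equation}\label{eq:tail}
\norm{v-f_j}_4\lesssim\bar\Theta_j^{1/2},\qquad\norm{\delta_yv}_4\lesssim(1+\lambda|y|)^{1/2}\bar\Theta_j^{1/2}.
\end{equation}
The same bounds hold for $\mathsf u=\cR^\perp v$, because the Riesz transforms are bounded on $L^4$. Let $\phi$ be the kernel of $S_j$. The identity of Constantin, E and Titi \cite{CET94},
\[
S_j(\mathsf uv)-f_jS_j\mathsf u=\int\phi(y)\,\delta_y\mathsf u\,\delta_yv\dd y-(\mathsf u-S_j\mathsf u)(v-f_j),
\]
shows that its left side is $O(\bar\Theta_j)$ in $L^2$. Since $\int f_j^3\,S_j\mathsf u\cdot\nabla f_j\dd x=0$, Bernstein's inequality gives
\[
|\langle f_j^3,S_jN(v)\rangle|\lesssim\norm{f_j}_\infty I_j^{1/2}\bar\Theta_j\lesssim\lambda^{3/2}(\cE/\rho_j)^{1/4}\,\bar\Theta_j^2 .
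\]
As $2\alpha<4h$, we conclude that
\[
\sum_{j\ge J}\rho_j|\langle f_j^3,S_jN(v)\rangle|\lesssim\cE^{1/4}\cI\sum_{j\ge J}\lambda^{2\alpha-1/2}\rho_j^{-1/4}\lesssim K^{2\alpha-1/2}\cE^{1/4}\cI .
\]

\subsubsection{Forcing error}
By \eqref{eq:bil} with $a=s$, $b=h$ and $p_1=\infty$, we have $\norm{\nabla\Delta^{-1}S_jN(Z,v)}_4\lesssim\lambda^{s+h}\norm{v}_4$. Also $\norm{\nabla(f_j^3)}_{4/3}\lesssim\norm{v}_4I_j^{1/2}$. Since $2(s+h+\alpha)\le1-17h$, the Cauchy--Schwarz inequality gives
\[
\sum_{j\ge J}\rho_j|\langle f_j^3,S_jN(Z,v)\rangle|\lesssim K^{(1-17h)/2}\,\cI^{1/2}\norm{v}_4^2 .
\]
By \eqref{eq:tail} with $j=J$, we have $\norm{v}_4^4\lesssim\cE+K^{-\mu}\cI$. Finally, the term with $G$ contributes at most $C(\cE+1)$.

\subsubsection{Conclusion}
Adding the estimates and using Young's inequality, we obtain
\[
\mathrm{d}\cE\preceq\Bigl(\bigl(-c+CK^{2\alpha-1/2}\cE^{1/4}+CK^{1-\mu}\bigr)\cI+CK^{1-17h}\cE+C\Bigr)\dd t .
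\]
Suppose that $\cE\le K^{2-h}$. Then $K^{2\alpha-1/2}\cE^{1/4}\le K^{-h/20}$, so the coefficient of $\cI$ is negative for large $J$. Moreover, \eqref{eq:Ebounds} gives $\cE\le K^{1-h/2}\cE^{1/2}\lesssim K\cD$. Thus, until $\cE$ reaches $K^{2-h}$,
\[
\mathrm{d}\cE\preceq C\bigl(K^{2-17h}\cD+1\bigr)\dd t .
\]
Initially $\cE\lesssim K^{4s}\le K^{2-40h}$. By \eqref{eq:super} and \eqref{eq:Dint},
\[
\Prob\Bigl(\sup_{t\le\varsigma}\cE_t\ge K^{2-h}\Bigr)\lesssim K^{-16h},
\]
uniformly in $R$. For fixed $J$, a bound on $\cE$ is a bound on $v$ in $X_*$. We let $R\to\infty$, then $J\to\infty$, and finally $n\to\infty$. \qed

\subsection{Proof of Theorem \ref{thm:main}}
We take $m=0$.

\subsubsection{Global existence}
Let
\[
\tau'_n=\tau_*\wedge\inf\{t<\tau_*:\norm{\theta_t}_{X_*}\ge n\},\qquad A_t=\theta_t\mathbf 1_{t<\tau'_n}.
\]
By \eqref{eq:bil} with $a=1/2-4h$ and $p_1=4$, the affine map
\[
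\tilde v\mapsto-N(A,Z+\tilde v)+N_\sharp(Z)
\]
is uniformly Lipschitz from $E$ to $E^-$, both for $E=X$ and for $E=Y$. Corollary \ref{cor:lip} gives a global solution $\tilde v$ for this source, with $\tilde v_0=\theta_0$ and continuous paths in $X$. By uniqueness, $v=\tilde v$ on $[0,\tau'_n)$.

On $\{\tau_*<\infty\}$, Proposition \ref{prop:L4} shows that $\tau'_n=\tau_*$ for some $n$. Then $\theta$ is bounded in $X$ on $[0,\tau_*)$, which is impossible. Hence $\tau_*=\infty$ almost surely, and $\tau_n'\to\infty$. If $\theta_0\in\cC^{-s_0}$, we can take $E=Y$, and $\theta$ is continuous in $Y\hookrightarrow\cC^{-s}$.

\subsubsection{Uniqueness}
Let $\theta'$ be a solution as in (2). Put $M_t=1+\norm{\theta_t}_X+\norm{\theta'_t}$, where the last norm is that of $X$ or of $B^{-1/2}_{\infty,1}$. The difference $w=\theta-\theta'$ solves \eqref{eq:linear} with $w_0=0$, $g=0$ and $F=-N(\theta+\theta',w)$. By \eqref{eq:bil} and \eqref{eq:bilend},
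\[
\norm{F}_{H^{-2-s}}\lesssim M\norm{w}_{H^{-1/2}}\lesssim M^2 .
\]
We apply Proposition \ref{prop:linear} with $p=q=2$ and $r=-s-2\alpha$, and set $U=\norm{w}_{B^{r-\mu/2}_{2,2}}^2$. Since $r-\mu/2<-1/2<r$, interpolation gives a finite exponent $n$ such that
\[
\mathrm{d}U\preceq\bigl(-c\norm{w}_{H^r}^2+CM^2\norm{w}_{H^{-1/2}}^2\bigr)\dd t\preceq CM^nU\dd t .
\]
The function $M^n$ is locally integrable. So $U_t\exp(-C\int_0^tM^n\dd r)$ is a non-negative local supermartingale starting from zero, and $w=0$. The argument also applies up to a stopping time.

\subsubsection{Continuous dependence}
The operator $\Lambda^\gamma$ is bounded from $E$ to $E^-$, so we may move $(\nu-\nu_n)\Lambda^\gamma$ into the source. By \eqref{eq:stab}, \eqref{eq:super} and localization, $Z^n\to Z$ in $C([0,T];Y)$ in probability. The same argument for the source \eqref{eq:trunc} then gives $v^{R,n}\to v^R$ in $C([0,T];X)$ in probability, for each $R$. The truncated and the true solution agree as long as the truncated one has norm less than $R$. Since $\Prob(\tau_R\le T)\to0$ as $R\to\infty$, (3) follows. \qed

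\section{Examples of noises $W$}\label{sec:examples}

All our examples follow from one pathwise estimate.

\begin{lemma}\label{lem:young}
Let $W$ be locally $H$-H\"older continuous with values in $B^r_{\infty,\infty}$, where $H\in(0,1]$ and $r+2H>-s_0$. Then \eqref{ass:z} holds.
\end{lemma}

\begin{proof}
We have $z_t=e^{t\Delta}W_t-\int_0^t\Delta e^{\tau\Delta}(W_t-W_{t-\tau})\dd\tau$. Hence, locally uniformly in $t$,
\[
\norm{\Delta_jz_t}_\infty\lesssim2^{-jr}\Bigl(t^He^{-c4^jt}+\int_0^t4^je^{-c4^j\tau}\tau^H\dd\tau\Bigr)\lesssim2^{-j(r+2H)} .
\]
Each block is continuous in time, and the claim follows.
\end{proof}

\subsection{Cylindrical noises}
Let $b$ be a continuous centered process with $b_0=0$ and $\E|b_t-b_r|^p\lesssim_p|t-r|^{pH}$ for all $p<\infty$. Let
\[
W=\sum_k|k|^\delta\,b^k\,e_k ,
\]
where the $b^k$ are independent copies of $b$. By the Marcinkiewicz--Zygmund inequality,
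\[
\E|\Delta_j(W_t-W_r)(x)|^p\lesssim_p\bigl(2^{j(1+\delta)}|t-r|^H\bigr)^p .
\]
Kolmogorov's criterion, Besov embedding and Lemma \ref{lem:young} give \eqref{ass:z} for $s_0>1+\delta-2H$. Thus Theorem \ref{thm:main} applies whenever
\[
\delta<2H-\tfrac12 .
\]
For Brownian motion this is $\dot W=\Lambda^\delta\xi$ with $\delta<1/2$. For $\delta=0$ it includes cylindrical fractional Brownian motion with any Hurst index $H>1/4$.

\subsection{Static noises}
For $W_t=t\zeta$ we can take $H=1$. The theorem therefore covers every $\mathcal F_0$-measurable force $\zeta\in B^r_{\infty,\infty}$ with $r>-5/2$. This includes spatial white noise and its derivatives of order less than $3/2$.

\section{Consequences}\label{sec:consequences}

We keep the parameters of Theorem \ref{thm:main}.

\subsection{Mollified noise and inviscid limit}

\begin{corollary}
Let $\theta^n$ be the solution with initial value $S_n\theta_0$, additive noise $S_nW$ and viscosity $\nu_n\to\nu\ge0$. Then $\theta^n\to\theta$ in $C([0,T];X)$ in probability, for every $T$.
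\end{corollary}

\begin{proof}
We have $S_n\theta_0\to\theta_0$ in $X$ and $S_nz\to z$ in $C([0,T];\cC^{-s_0})$. Apply Theorem \ref{thm:main}(3).
\end{proof}

No counterterm appears, the strength of the non-linearity is fixed, and the two limits can be taken at arbitrary relative speeds.

\subsection{Unique ergodicity}
Let $\dot W=\Lambda^\delta\xi$, where $\xi$ is a space-time white noise independent of the $\beta^k$, and let $0\le\delta<s_0$. By pathwise uniqueness and the Yamada--Watanabe theorem, the solutions are unique in law and form a Markov process on $X$. Its transition semigroup $(\mathcal P_t)$ is Feller by Theorem \ref{thm:main}(3).

\begin{theorem}\label{thm:ergodic}
For every $\eps>0$ and $\nu\ge0$, the semigroup $(\mathcal P_t)$ is strong Feller and has exactly one invariant probability measure.
\end{theorem}

\begin{proof}
\emph{Existence.} We have $\E|\Delta_jz^{(m)}_t(x)|^2\lesssim2^{j(2+2\delta)}/(4^j+m)$. Gaussian moment bounds and Besov embedding give
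\[
\eta_m:=\sup_t\bigl(\E\norm{z^{(m)}_t}_{\cC^{-s_0}}^Q\bigr)^{1/Q}\to0\qquad(m\to\infty).
\]
Let $\theta_0=0$, and decompose $\theta=Z+v$ with mass $m$. We apply Lemma \ref{lem:ham} to $\log(1+\cH/R)$. Since $\cH\le\cD$, we have $\cD/(R+\cH)\ge1/2$ on $\{\cD\ge R\}$. Together with \eqref{eq:Z} and $Q\ge8$, this yields, uniformly in $T$,
\[
\frac1T\int_0^T\Prob\bigl(\cD_t\ge R\text{ or }\norm{Z_t}_Y\ge1\bigr)\dd t\lesssim\eta_m^4+\eta_m^Q+\frac{\eta_m^8+m^2\eta_m^2}{R}.
\]
The right side is arbitrarily small if we choose first $m$ and then $R$ large. Bounded sets of $Y$ and of $H^{1/2-\alpha}$ are relatively compact in $X$. So the time averages of the law of $\theta$ are tight, and the Krylov--Bogoliubov theorem applies.

\emph{Strong Feller property.} Fix $T$, $R$ and $\theta_0,\theta_0'\in X$, and put $\zeta_t=(1-t/T)_+$. Let $w$ be the $X$-valued solution from Corollary \ref{cor:lip} for
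\[
w_0=\theta_0'-\theta_0,\qquad g=0,\qquad F(w)=-2N(\Pi^X_R\theta,w)-\zeta N(\Pi^X_1w).
\]
Here $F(w)=-N(A,w)$ with $\norm{A}_X\le2R+1$. By \eqref{eq:stab} and Corollary \ref{cor:smooth},
\begin{equation}\label{eq:wsmall}
\Prob\Bigl(\sup_{t\le T}\norm{w_t}_X\ge1\Bigr)\lesssim_{R,T}\norm{w_0}_X^Q,\qquad\E\int_0^T\norm{w}_2^2\dd t\lesssim_{R,T}\norm{w_0}_X^2 .
\end{equation}
Let $\tau$ be the first time at which $\norm{\theta_t}_X\ge R$, $\norm{w_t}_X\ge1$ or $\int_0^t\norm{w}_2^2\dd r\ge1$. Let $\theta'$ be the solution with initial value $\theta_0'$ and additive noise
\[
W'_t=W_t-\frac1T\int_0^{t\wedge\tau\wedge T}w\dd r .
\]
This noise satisfies \eqref{ass:z}, because the heat convolution of the shift is continuous in $H^1\hookrightarrow\cC^0$.

Up to $\tau\wedge T$, the process $\theta+\zeta w$ solves the same equation as $\theta'$. Hence $\theta'_T=\theta_T$ on $\{\tau>T\}$. Since $\norm{\Lambda^{-\delta}w}_2\le\norm{w}_2$, Girsanov's theorem gives an equivalent measure under which $\theta'_T$ has law $\mathcal P_T(\theta_0',\cdot)$. By Pinsker's inequality and \eqref{eq:wsmall},
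\[
\limsup_{\theta_0'\to\theta_0}\norm{\mathcal P_T(\theta_0',\cdot)-\mathcal P_T(\theta_0,\cdot)}_{\rm TV}\le2\,\Prob\Bigl(\sup_{t\le T}\norm{\theta_t}_X\ge R\Bigr).
\]
The right side tends to zero as $R\to\infty$.

\emph{Uniqueness.} A strong Feller semigroup has at most one invariant probability measure if some point lies in the support of all of them; see \cite[Corollary 3.17]{HM06}. We show that $0$ is such a point.

Let $\mathcal O\subset X$ be an open ball around $0$, and let $\theta_0\in X$. For $W=0$ and $m=0$ we have $Z=0$, and Lemma \ref{lem:ham} gives $\E\int_0^\infty\norm{\theta}_X^2\dd t<\infty$. So there is $t$ such that this solution lies in $\mathcal O$ at time $t$ with positive probability. By Theorem \ref{thm:main}(3), the same holds for every deterministic noise whose heat convolution is small in $C([0,t];\cC^{-s_0})$. The centered Gaussian process $z$ is that small with positive probability, and it is independent of the $\beta^k$. Conditioning on $z$ gives $\mathcal P_t(\theta_0,\mathcal O)>0$. By continuity of paths, $t$ can be taken rational. Hence every invariant measure charges $\mathcal O$.
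\end{proof}

\appendix
\section{Auxiliary results}

\subsection{A commutator lemma}
The following is a dyadic form of the cancellation used in \cite{Res95,Mar08}.

\begin{lemma}\label{lem:bilinear}
Let $p,p_1\in[2,\infty]$, $q\in[1,\infty]$, $a>0$ and $a+b<1$. Assume either $b>0$, or $p\le p_1$ and $b>-2/p_1$. Then
\begin{equation}\label{eq:bil}
\norm{N(f,g)}_{B^{-1-a-b-2/p_1}_{p,q}}\lesssim\norm{f}_{B^{-a}_{p_1,\infty}}\norm{g}_{B^{-b}_{p,q}} .
\end{equation}
Moreover, if $1/p_0=1/p_1+1/2$, then
\begin{equation}\label{eq:bilend}
\norm{N(f,g)}_{B^{-2}_{p_0,\infty}}\lesssim\norm{f}_{B^{-1/2}_{p_1,2}}\norm{g}_{H^{-1/2}} .
\end{equation}
Here $N(f,g)$ is defined as $\sum_{l,n}N(\Delta_lf,\Delta_ng)$.
\end{lemma}

\begin{proof}
Write $f_l=\Delta_lf$ and $g_n=\Delta_ng$. The term $\Delta_jN(f_l,g_n)$ vanishes unless the two largest of $j,l,n$ differ by at most $3$. We claim that, whenever $1/p_0=1/p_1+1/p_2\le1$,
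\begin{equation}\label{eq:block}
\norm{\Delta_jN(f_l,g_n)}_{p_0}\lesssim2^{2j-\max\{l,n\}}\norm{f_l}_{p_1}\norm{g_n}_{p_2}.
\end{equation}
If $|l-n|>3$, this follows from the inequalities of H\"older and Bernstein. Otherwise $\cR^\perp$ acts on both $f_l$ and $g_n$ as convolution with one odd kernel $\mathcal K$ satisfying $\int|y||\mathcal K(y)|\dd y\lesssim2^{-l}$. Therefore
\[
\langle N(f_l,g_n),\varphi\rangle=-\frac12\iint g_n(x)f_l(x-y)\,\mathcal K(y)\cdot\bigl(\nabla\varphi(x)-\nabla\varphi(x-y)\bigr)\dd y\dd x .
\]
This is at most $C2^{-l}\norm{f_l}_{p_1}\norm{g_n}_{p_2}\norm{\nabla^2\varphi}_{p_0'}$. Replacing $\varphi$ by $\Delta_j\varphi$ proves \eqref{eq:block}. Since $2^{-\max\{l,n\}}=2^{-|l-n|/2}2^{-(l+n)/2}$, the bound \eqref{eq:bilend} follows.

For \eqref{eq:bil}, normalize $\norm{f}_{B^{-a}_{p_1,\infty}}=1$ and put $c_n=2^{-nb}\norm{g_n}_p$. We use \eqref{eq:block} with $p_2=p$, followed by Bernstein's inequality from $L^{p_0}$ to $L^p$. This bounds $2^{-j(1+a+b+2/p_1)}\norm{\Delta_jN(f_l,g_n)}_p$ by a constant times
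\[
2^{(1-a-b)(j-n)}c_n,\qquad2^{a(l-j)}c_n,\qquad\text{or}\qquad2^{b(n-j)}c_n,
\]
according to whether $j$, $l$ or $n$ is the smallest index. In the last case, if $p\le p_1$, we can instead take $p_0=p$ and apply Bernstein's inequality to $g_n$. This gives $2^{(b+2/p_1)(n-j)}c_n$. Young's inequality for sequences concludes the proof.
\end{proof}

\subsection{Increments and the $L^4$ dissipation}

\begin{lemma}\label{lem:incr}
Let $f$ be smooth, $I=\int f^2|\nabla f|^2\dd x$ and $\delta_yf=f(\cdot-y)-f$. With absolute constants,
\[
\norm{\delta_yf}_4^2\lesssim|y|\,I^{1/2},\qquad\norm{\Delta_lf}_4^2+\norm{f\Delta_lf}_2\lesssim2^{-l}I^{1/2}.
\]
\end{lemma}

\begin{proof}
For real $a,b$ we have $(|a|+|b|)|a-b|\le2\bigl|a|a|-b|b|\bigr|$. Since $\norm{\nabla(f|f|)}_2=2I^{1/2}$, it follows that
\[
\bigl\lVert(|f|+|f(\cdot-y)|)\,\delta_yf\bigr\rVert_2\le4|y|\,I^{1/2}.
\]
This bounds both $\norm{\delta_yf}_4^2$ and $\norm{f\delta_yf}_2$. The kernel $\phi_l$ of $\Delta_l$ has integral zero, so $\Delta_lf=\int\phi_l(y)\,\delta_yf\dd y$. Minkowski's inequality gives the remaining bounds.
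\end{proof}

\begin{thebibliography}{HLZZ23}
\small

\bibitem[Agr24]{Agr24} A. Agresti, \emph{Delayed blow-up and enhanced diffusion by transport noise for systems of reaction-diffusion equations}, Stoch. Partial Differ. Equ. Anal. Comput. 12 (2024).

\bibitem[BG26]{BG26} M. Bagnara and L. Galeati, \emph{Refined uniqueness results for 2D Euler and gSQG with rough Kraichnan noise}, arXiv:2601.05982.

\bibitem[BGM24]{BGM24} M. Bagnara, L. Galeati and M. Maurelli, \emph{Regularization by rough Kraichnan noise for the generalised SQG equations}, arXiv:2405.12181.

\bibitem[BLW23]{BLW23} F. Bechtold, T. Lange and J. Wichmann, \emph{On convex integration solutions to the surface quasi-geostrophic equation driven by generic additive noise}, arXiv preprint, November 2023.

\bibitem[BSV19]{BSV19} T. Buckmaster, S. Shkoller and V. Vicol, \emph{Nonuniqueness of weak solutions to the SQG equation}, Comm. Pure Appl. Math. 72 (2019).

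\bibitem[CKL21]{CKL21} X. Cheng, H. Kwon and D. Li, \emph{Non-uniqueness of steady-state weak solutions to the surface quasi-geostrophic equations}, Comm. Math. Phys. 388 (2021).

\bibitem[CM23]{CM23} M. Coghi and M. Maurelli, \emph{Existence and uniqueness by Kraichnan noise for 2D Euler equations with unbounded vorticity}, arXiv:2308.03216.

\bibitem[CET94]{CET94} P. Constantin, W. E and E. S. Titi, \emph{Onsager's conjecture on the energy conservation for solutions of Euler's equation}, Comm. Math. Phys. 165 (1994).

\bibitem[DGP25]{DGP25} T. D. Drivas, L. Galeati and U. Pappalettera, \emph{Anomalous dissipation and regularization in isotropic Gaussian turbulence}, arXiv:2509.10211.

\bibitem[FL21]{FL21} F. Flandoli and D. Luo, \emph{High mode transport noise improves vorticity blow-up control in 3D Navier--Stokes equations}, Probab. Theory Related Fields 180 (2021).

\bibitem[FS21]{FS21} P. Forstner and M. Saal, \emph{Surface quasi-geostrophic equation driven by space-time white noise}, arXiv preprint, 2021.

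\bibitem[Gal20]{Gal20} L. Galeati, \emph{On the convergence of stochastic transport equations to a deterministic parabolic one}, Stoch. Partial Differ. Equ. Anal. Comput. 8 (2020).

\bibitem[GGM24]{GGM24} L. Galeati, F. Grotto and M. Maurelli, \emph{Anomalous regularization in Kraichnan's passive scalar model}, arXiv:2407.16668.

\bibitem[GLP26]{GLP26} L. Galeati, E. Luongo and U. Pappalettera, \emph{Anomalous properties of 2D active scalars perturbed by rough transport noise}, arXiv:2609.25897.

\bibitem[GK95]{GK95} K. Gaw\k{e}dzki and A. Kupiainen, \emph{Anomalous scaling of the passive scalar}, Phys. Rev. Lett. 75 (1995).

\bibitem[HM06]{HM06} M. Hairer and J. C. Mattingly, \emph{Ergodicity of the 2D Navier--Stokes equations with degenerate stochastic forcing}, Ann. of Math. 164 (2006).

\bibitem[HR24]{HR24} M. Hairer and T. Rosati, \emph{Global existence for perturbations of the 2D stochastic Navier--Stokes equations with space-time white noise}, Ann. PDE 10 (2024).

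\bibitem[HLP24]{HLP24} M. Hofmanov\'a, T. Lange and U. Pappalettera, \emph{Global existence and non-uniqueness of 3D Euler equations perturbed by transport noise}, Probab. Theory Related Fields 188 (2024).

\bibitem[HLZZ23]{HLZZ23} M. Hofmanov\'a, X. Luo, R. Zhu and X. Zhu, \emph{Surface quasi-geostrophic equation perturbed by derivatives of space-time white noise}, arXiv:2308.14358.

\bibitem[HZZ23]{HZZ23} M. Hofmanov\'a, R. Zhu and X. Zhu, \emph{A class of supercritical/critical singular stochastic PDEs: existence, non-uniqueness, non-Gaussianity, non-unique ergodicity}, J. Funct. Anal. 285 (2023).

\bibitem[JL24]{JL24} S. Jiao and D. Luo, \emph{Well-posedness of stochastic mSQG equations with Kraichnan noise and $L^p$ data}, arXiv:2405.01045.

\bibitem[Kra68]{Kra68} R. H. Kraichnan, \emph{Small-scale structure of a scalar field convected by turbulence}, Phys. Fluids 11 (1968).

\bibitem[LT26]{LT26} D. Luo and B. Tang, \emph{Anomalous regularity and scaling limit by rough transport noise for stochastic 2D fluid models on the torus}, arXiv:2611.12003.

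\bibitem[Mar08]{Mar08} F. Marchand, \emph{Existence and regularity of weak solutions to the quasi-geostrophic equations in the spaces $L^p$ or $\dot H^{-1/2}$}, Comm. Math. Phys. 277 (2008).

\bibitem[Res95]{Res95} S. Resnick, \emph{Dynamical problems in non-linear advective partial differential equations}, Ph.D. thesis, University of Chicago, 1995.

\bibitem[Row25]{Row25} K. Rowan, \emph{The Obukhov--Corrsin spectrum of passive scalar turbulence through anomalous regularization}, arXiv:2512.02853.

\bibitem[Roz90]{Roz90} B. L. Rozovskii, \emph{Stochastic evolution systems}, Kluwer, 1990.

\bibitem[Yam26]{Yam26} K. Yamazaki, \emph{Remarks on the two-dimensional Cahn--Hilliard equation forced by divergence of space-time white noise}, arXiv:2608.29534.

\end{thebibliography}

\end{document}
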